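\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, total={5.76in, 8.5in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\title[The optimal blow-up rate for noncompact Ricci flows]{The optimal blow-up rate for noncompact Ricci flows with nonnegative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lynch and Royo Abrego showed that a simply connected, $\kappa$-noncollapsed Type~I ancient Ricci flow with nonnegative sectional curvature is the product of a Euclidean space and a compact solution. We determine the exact growth condition under which the corresponding rigidity holds at a finite singular time $T$. If a complete flow on $\mathbb{R}^n$ with nonnegative sectional curvature has a singular point, then its curvature is at least a constant times $(T-t)^{-2}|\log(T-t)|^{-1}$ along a sequence of times. In every dimension $n\geq 3$ we exhibit a solution which attains this rate. It follows that below this rate, and in particular in the Type~I case, every singular point of a simply connected flow with nonnegative sectional curvature comes from a compact factor. We also remove the noncollapsing assumption from the splitting theorem for ancient solutions.
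\end{abstract}

\maketitle

\section{Introduction}

Singular and ancient solutions of the Ricci flow are sorted into types according to the growth of their curvature. A solution is Type~I if $|\Rm|\leq C/(T-t)$, which is the rate of a shrinking sphere, and is Type~II otherwise. Type~II solutions may grow at many different rates, and it is a basic problem to decide which rates are compatible with a given curvature condition and topology.

For noncompact ancient solutions with nonnegative sectional curvature, Type~I growth is very restrictive. Lynch and Royo Abrego \cite{LRA} proved that such a solution, if it is simply connected and $\kappa$-noncollapsed, is the product of $\mathbb{R}^m$ with a compact solution. Thus all of its curvature is carried by a compact factor. Their theorem applies to the blow-up limits at a Type~I singularity, but it does not constrain the flow which forms the singularity. In this paper we prove a rigidity theorem for that flow itself. It holds far beyond the Type~I regime, and we locate the exact rate at which it breaks down.

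All flows considered here are connected and complete, and have bounded curvature on compact time intervals. When we say that a flow has nonnegative sectional curvature, we mean that this holds at every time. It is enough for the initial metric to have nonnegative curvature operator, or to be weakly PIC2 (see \cite{BS, CRW}). Given a flow on $[0,T)$ with $T<\infty$, a point $p$ is called singular if there is no neighbourhood of $p$ on which $|\Rm|$ stays bounded as $t\to T$. We denote the scalar curvature by $R$, and set
\[K(t):=\sup_{M\times[0,t]}R.\]

Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g(t))$, $t\in[0,T)$, be a Ricci flow with nonnegative sectional curvature, where $M$ is diffeomorphic to $\mathbb{R}^n$ and $T<\infty$. If the flow has a singular point, then there is a constant $c>0$ such that
\begin{equation}\label{integral bound}
\int_0^t\sqrt{K(s)}\,ds\geq c\sqrt{|\log(T-t)|}
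\end{equation}
for all $t$ sufficiently close to $T$. In particular,
\begin{equation}\label{rate}
\limsup_{t\to T}\;(T-t)^2\,|\log(T-t)|\,\sup_M|\Rm|>0.
\end{equation}
\end{theorem}

No symmetry, noncollapsing or asymptotic behaviour is assumed. Since a complete noncompact manifold with positive sectional curvature is diffeomorphic to $\mathbb{R}^n$, the theorem applies to all such flows. Combining it with a splitting theorem of Ni \cite{Ni}, we obtain the finite-time counterpart of the result in \cite{LRA}.

\begin{corollary}\label{splitting}
Let $(M,g(t))$, $t\in[0,T)$, be a simply connected Ricci flow with nonnegative sectional curvature, where $T<\infty$. Suppose that
\[\sup_M|\Rm|=o\bigg(\frac{1}{(T-t)^2\,|\log(T-t)|}\bigg)\]
as $t\to T$. Then $(M,g(t))$ is the product of a compact solution with a solution which is diffeomorphic to $\mathbb{R}^m$, $0\leq m\leq n$, and has no singular points.
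\end{corollary}

Both statements are optimal, including the power of the logarithm.

\begin{theorem}\label{example}
For every $n\geq3$ there is a rotationally symmetric Ricci flow on $\mathbb{R}^n\times[0,T)$, $T<\infty$, which has positive curvature operator, is singular at the origin, and satisfies
\[\sup_{\mathbb{R}^n}|\Rm|\leq\frac{C}{(T-t)^2\,|\log(T-t)|}\]
for all $t$ sufficiently close to $T$.
\end{theorem}

The rate can be understood as follows. The high curvature region of a positively curved flow on $\mathbb{R}^n$ is a cap, which moves outwards at a speed of at most $C\sqrt{K}$. The cap is sharp only where the manifold has almost stopped widening. But the widening is governed by a heat equation, so at distance $L$ it is at least of order $e^{-CL^2}$. To reach curvature $(T-t)^{-1}$, the cap must therefore travel a distance of order $\sqrt{|\log(T-t)|}$.

Ni's splitting theorem also leads to a short proof that the noncollapsing assumption in \cite[Theorem~1.1]{LRA} is unnecessary.

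\begin{theorem}\label{ancient}
Let $(M,g(t))$, $t\in(-\infty,T]$, be a simply connected Type~I ancient solution with nonnegative sectional curvature. Then $(M,g(t))$ is the product of a flat $\mathbb{R}^m$, $0\leq m\leq n$, with a compact solution.
\end{theorem}

The compact factor can be collapsed, as the examples of Bakas, Kong and Ni \cite{BKN} show.

Two natural questions are not settled here. First, Theorem~\ref{main} does not cover a flow whose curvature becomes unbounded only at spatial infinity. Second, we have not found the optimal growth condition in Theorem~\ref{ancient}. The Bryant soliton shows that bounded curvature is not enough, and we expect that it suffices for $\sup_M|\Rm|$ to tend to zero as $t\to-\infty$.

\subsection{Further related work}
Perelman's standard solution \cite{Per2} is a nonnegatively curved flow on $\mathbb{R}^3$ with a cylindrical end, which becomes singular everywhere at once. The closest precursor of Theorem~\ref{example} is due to Wu \cite{Wu}, who constructed rotationally symmetric flows on $\mathbb{R}^n$ with blow-up rate $(T-t)^{-1-\lambda}$ for each $\lambda\geq1$. Our example blows up more slowly than all of these. Di Giovanni \cite{DG} showed that broad classes of rotationally symmetric flows on $\mathbb{R}^n$ have only Type~II singularities. We are not aware of an earlier general lower bound which improves on the Type~I rate. On the sphere, Angenent, Isenberg and Knopf \cite{AIK} constructed degenerate neckpinches with rates $(T-t)^{-2+2/k}$, $k\geq3$. By Theorem~\ref{main}, none of these rates can occur at a singular point of a nonnegatively curved flow on $\mathbb{R}^n$.

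Cabezas-Rivas and Wilking \cite{CRW} related the existence time of weakly PIC2 flows on open manifolds to volume growth. Enders, M\"uller and Topping \cite{EMT} showed that blow-ups at Type~I singular points are nonflat shrinking solitons. For recent progress on ancient solutions with cylindrical asymptotics, see \cite{Has, BL, Deng}.

The use of convex solutions of the heat equation along the Ricci flow goes back to Ni \cite{Ni}. Comparing a solution of the Lichnerowicz heat equation with the Ricci curvature is an idea found in the work of Anderson--Chow \cite{AC} and Brendle \cite{Bre}.

\subsection{Outline}
In Section~\ref{convex section} we collect comparison principles for the Lichnerowicz heat equation. We also recall Ni's construction of a convex solution $u$ of the heat equation with $|\nabla u|\leq1$.

In Section~\ref{main section} we prove Theorem~\ref{main} and Corollary~\ref{splitting}. The Hessian of $u$ and the tensor $g+2(t-t_0)\Ric$ solve the same linear equation. We show that a lower bound for the first in terms of the second persists on a ball whose radius decreases by roughly $\int\sqrt{K}$. This gives $\Delta u\geq c\,\delta R$ for an explicit $\delta>0$. On the other hand $\Delta u\leq C+\sqrt R$, so the curvature is at most $C\delta^{-2}$.

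In Section~\ref{example section} we prove Theorem~\ref{example} by means of an explicit barrier, and in Section~\ref{ancient section} we prove Theorem~\ref{ancient}.

\section{Convex solutions of the heat equation}\label{convex section}

Throughout this section, $(M,g(t))$ is a Ricci flow with nonnegative sectional curvature. Thus $0\leq\Ric\leq Rg$ and $|\Rm|\leq C(n)R$, and distances are nonincreasing in time. We write $\Box=\partial_t-\Delta$, and denote by $B_t(p,r)$ the closed $g(t)$-ball of radius $r$ about $p$.

Let $D_t$ be the time derivative given by Uhlenbeck's trick, so that $D_tg=0$. The Lichnerowicz heat equation for a symmetric two-tensor $h$ reads
\begin{equation}\label{lich}
(D_t-\Delta)h=2\Rm*h,\qquad(\Rm*h)_{ij}:=\Rm_{ikjl}h_{kl}.
\end{equation}
The Ricci tensor solves \eqref{lich}, as does the Hessian of any solution of $\Box u=0$ (see \cite{CLN}). Since $\Rm*g=\Ric$, for any fixed $t_0$ the tensor
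\begin{equation}\label{H}
H:=g+2(t-t_0)\Ric
\end{equation}
is a solution too.

Let $h$ solve \eqref{lich}, and let $\mu$ be its largest eigenvalue. Given a point of spacetime, choose a unit eigenvector $e$ for $\mu$, and extend it to a unit vector field for which $\nabla e$, $\Delta e$ and $D_te$ vanish at that point. Then $h(e,e)$ touches $\mu$ from below. Evaluating $\Rm*h$ in an eigenbasis of $h$, and using the sign of the sectional curvature, we find that
\begin{equation}\label{eigenvalue}
\Box\mu\leq2\Ric(e,e)\,\mu
\end{equation}
in the barrier sense.

Now fix $p\in M$, and suppose that $R\leq\Lambda$ on $M\times[a,b]$, where $\Lambda>0$. Let $d$ denote the $g(t)$-distance to $p$. Laplacian comparison gives $\Delta d^2\leq2n$, and Hamilton's distance distortion estimate \cite[Section~17]{Ham95} gives $\partial_td\geq-C(n)\sqrt\Lambda$. Therefore
\begin{equation}\label{distance}
\Box d^2\geq-2n-C(n)\sqrt\Lambda\,d.
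\end{equation}
As usual, this is meant in the sense of upper barriers, up to an arbitrarily small error. The function $f:=(d^2+\Lambda^{-1})^{1/2}$ then satisfies $|\nabla f|\leq1$ and $\Box f\geq-C(n)\sqrt\Lambda$. Hence there is a constant $C_1=C_1(n)$ such that
\begin{equation}\label{psi}
\psi:=\exp\big(\sqrt\Lambda\,f+C_1\Lambda(t-a)\big)\qquad\text{satisfies}\qquad\Box\psi\geq3\Lambda\psi.
\end{equation}

\begin{lemma}\label{comparison}
Let $h$ be a bounded solution of \eqref{lich} on $M\times[a,b]$, and let $A>0$. If $h\leq A\psi g$ at time $a$, then $h\leq A\psi g$ on $M\times[a,b]$.
\end{lemma}

\begin{proof}
Suppose that $A':=\sup\mu/\psi$ exceeds $A$. Since $\mu$ is bounded and $\psi$ is proper, the supremum is attained, necessarily at a time $t>a$. At that point $\mu-A'\psi$ has a maximum with value zero. Using \eqref{eigenvalue} and \eqref{psi}, we obtain
\[0\leq\Box(\mu-A'\psi)\leq2\Lambda\mu-3\Lambda A'\psi<0,\]
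which is a contradiction.
\end{proof}

The next lemma shows that positivity decays no faster than a Gaussian.

\begin{lemma}\label{gaussian}
Let $h$ be a bounded, positive definite solution of \eqref{lich} on $M\times[a,b]$, where $a<b$. There are constants $c,B>0$ such that $h\geq c\,e^{-Bd^2}g$ at time $b$.
\end{lemma}

\begin{proof}
Let $\mu<0$ be the largest eigenvalue of $-h$, so that $\Box\mu\leq0$ by \eqref{eigenvalue}. Choose $c>0$ so that $\mu\leq-c$ on the compact set $\{d\leq1\}\subset M\times[a,b]$. For $t>a$, define $\varphi:=c\exp(-B'd^2/(t-a))$. Where $d\geq1$, \eqref{distance} gives
\[\frac{\Box\varphi}{\varphi}\leq\frac{B'd^2}{(t-a)^2}\Big(1+(b-a)\big(2n+C(n)\sqrt\Lambda\big)-4B'\Big).\]
We fix $B'$ so large that the right-hand side is negative.

We have $\mu+\varphi\leq0$ on $\{d\leq1\}$, and $\varphi\to0$ uniformly on $\{d\geq1\}$ as $t\to a$. Hence, if $A':=\sup(\mu+\varphi)/\psi$ were positive, it would be attained at a point where $d>1$ and $t>a$. There we would have
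\[0\leq\Box(\mu+\varphi-A'\psi)\leq-3\Lambda A'\psi<0.\]
Consequently $\mu+\varphi\leq0$ everywhere, and the claim follows with $B=B'/(b-a)$.
\end{proof}

The following proposition is due to Ni \cite{Ni}. We recall the argument, because we need some properties of the function $u$.

\begin{proposition}\label{ni}
Let $(M,g(t))$, $t\in[0,T)$, be a simply connected Ricci flow with nonnegative sectional curvature.
\begin{itemize}
\item[(i)] The flow is the product of a compact solution with a solution which is diffeomorphic to $\mathbb{R}^m$, $0\leq m\leq n$.
\item[(ii)] If $M$ is diffeomorphic to $\mathbb{R}^n$, there are times $0<t_*<t_0<T$ and a solution of $\Box u=0$ on $M\times[t_*,T)$ with the following properties. We have $|\nabla u|\leq1$. The Hessian $\nabla^2u$ is nonnegative, is bounded on compact time intervals, and is positive definite for $t\in[t_*,t_0]$.
\end{itemize}
\end{proposition}

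\begin{proof}
We may assume $M$ is noncompact. Let $\beta$ be the supremum of the Busemann functions of all $g(0)$-rays issuing from a fixed point. This function is convex, $1$-Lipschitz, proper and bounded from below \cite{CG}. Let $u$ be the solution of the heat equation of linear growth with initial value $\beta$. It is shown in \cite{Ni} that $u$ is convex for $t>0$.

Since $\Box|\nabla u|^2=-2|\nabla^2u|^2$, we have $|\nabla u|\leq1$. Bernstein's method then bounds $\nabla^2u$ on compact subintervals of $(0,T)$. Moreover, $u-\beta$ is bounded on compact time intervals, so $u(\cdot,t)$ is proper and bounded from below.

As $\nabla^2u\geq0$ implies $\Rm*\nabla^2u\geq0$, Hamilton's strong maximum principle \cite[Lemma~8.2]{Ham86} applies. It provides an interval $[t_*,t_0]$ on which the kernel of $\nabla^2u$ is parallel and independent of time. By de Rham's theorem, $(M,g(t_0))$ splits as $N\times M'$, where $N$ is tangent to the kernel.

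Along a geodesic in a copy of $N$, the function $u(\cdot,t_0)$ is affine and bounded from below, and is hence constant. Since this function is proper, $N$ is compact. The factor $M'$ carries a strictly convex exhaustion function, and is therefore diffeomorphic to $\mathbb{R}^m$. The splitting extends to later times by uniqueness \cite{CZ}, and to earlier times by a theorem of Kotschwar \cite{Kot}. This proves (i).

If $M$ is contractible, the closed manifold $N$ must be a point. The kernel is then trivial, which gives (ii).
\end{proof}

Finally, we need an upper bound for $\Delta u$ which grows only like the square root of the curvature. The computation is a variant of the one behind Perelman's $\mathcal{F}$-functional \cite{Per1}.

\begin{lemma}\label{square root}
Let $u$ and $t_0$ be as in Proposition~\ref{ni}(ii), and set $C_0:=\sup_M\Delta u(\cdot,t_0)$. Then $\Delta u\leq C_0+\sqrt R$ on $M\times[t_0,T)$.
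\end{lemma}

\begin{proof}
We have $\Box|\nabla u|^2=-2|\nabla^2u|^2$, $\Box\Delta u=2\langle\Ric,\nabla^2u\rangle$ and $\Box R=2|\Ric|^2$. Hence, for each constant $\lambda>0$,
\[\Box\big(|\nabla u|^2+2\lambda\Delta u-\lambda^2R\big)=-2|\nabla^2u-\lambda\Ric|^2\leq0.\]
The function in parentheses is bounded on compact time intervals, and is at most $1+2\lambda C_0$ at time $t_0$. By the maximum principle this bound persists, so
\[\Delta u\leq C_0+\frac1{2\lambda}+\frac\lambda2R.\]
We now take the infimum over $\lambda$.
\end{proof}

\section{A lower bound for the blow-up rate}\label{main section}

In this section we prove Theorem~\ref{main}. Let $(M,g(t))$, $t\in[0,T)$, be a Ricci flow with nonnegative sectional curvature, where $M$ is diffeomorphic to $\mathbb{R}^n$ and $T<\infty$. Let $u$ and $t_0$ be as in Proposition~\ref{ni}(ii). For $j\geq0$ we define
\[\tau_j:=2^{-j}(T-t_0),\qquad t_j:=T-\tau_j,\]
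and we write
\[L(t):=\int_0^t\sqrt{K(s)}\,ds.\]
The key step is the following local curvature estimate.

\begin{proposition}\label{local estimate}
For each $p\in M$ there is a constant $C$ such that, for every $J\geq1$,
\[R(\cdot,t_J)\leq C\exp\big(C\,L(t_{J+1})^2\big)\qquad\text{in }B_{t_J}(p,1).\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on the flow and on $p$, but not on $j$ or $J$. Let $h:=\nabla^2u$, and let $H$ be given by \eqref{H}. We set
\[\Lambda_j:=\max\{K(t_{j+1}),2^j\},\qquad A_j:=1+2\tau_0\Lambda_j.\]
On $M\times[t_j,t_{j+1}]$ we then have $R\leq\Lambda_j$ and $g\leq H\leq A_jg$.

\emph{Step 1: Choice of radii.} With $C_1$ as in \eqref{psi}, define
\[\ell_j:=C_1\tau_j\sqrt{\Lambda_j}+\frac{1+\log(2^{j+2}A_j)}{\sqrt{\Lambda_j}}.\]
Let $\rho_J:=1$, and let $\rho_j:=\rho_{j+1}+\ell_j$ for $0\leq j<J$.

Since $2^j\leq\Lambda_j$, the second term in $\ell_j$ is at most $C\Lambda_j^{-1/4}\leq C2^{-j/4}$. For the first term we use that $K$ is nondecreasing and $t_{j+2}-t_{j+1}=\tau_j/4$. This gives
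\[\tau_j\sqrt{\Lambda_j}\leq\tau_02^{-j/2}+4\int_{t_{j+1}}^{t_{j+2}}\sqrt{K(s)}\,ds.\]
Summing over $j<J$, we obtain
\begin{equation}\label{radius}
\rho_0\leq C\big(1+L(t_{J+1})\big).
\end{equation}

By Lemma~\ref{gaussian}, applied on $[t_*,t_0]$, we have $h\geq\delta g$ in $B_{t_0}(p,\rho_0)$ at time $t_0$, where
\begin{equation}\label{delta}
\delta:=c\,e^{-B\rho_0^2}.
\end{equation}
We may assume that $c\leq1$.

\emph{Step 2: The lower bound for $h$ persists.} The tensor $w:=H-\delta^{-1}h$ solves \eqref{lich} and is bounded on compact time intervals. Since $h\geq0$, we have $w\leq H$ everywhere. Let $\varepsilon_j:=\frac12-2^{-j-1}$. We claim that, for $0\leq j\leq J$,
\begin{equation}\label{induction}
w\leq\varepsilon_jH\qquad\text{in }B_{t_j}(p,\rho_j)\text{ at time }t_j.
\end{equation}
For $j=0$ this holds by the choice of $\delta$, because $H=g$ at time $t_0$.

Suppose that \eqref{induction} holds for some $j<J$, and consider the solution $v:=w-\varepsilon_jH$ of \eqref{lich}. At time $t_j$ we have $v\leq0$ in $B_{t_j}(p,\rho_j)$, and $v\leq H\leq A_jg$ everywhere. Define
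\[\psi_j:=\exp\Big(\sqrt{\Lambda_j}\,\big((d^2+\Lambda_j^{-1})^{1/2}-\rho_j\big)+C_1\Lambda_j(t-t_j)\Big).\]
This is a constant multiple of the function \eqref{psi} for the interval $[t_j,t_{j+1}]$. At time $t_j$ it is at least $1$ outside $B_{t_j}(p,\rho_j)$. So $v\leq A_j\psi_jg$ at time $t_j$, and by Lemma~\ref{comparison} the same is true at time $t_{j+1}$.

In $B_{t_{j+1}}(p,\rho_{j+1})$ at time $t_{j+1}$, the definition of $\ell_j$ yields
\[A_j\psi_j\leq A_j\exp\big(1-\sqrt{\Lambda_j}\,\ell_j+C_1\Lambda_j\tau_j\big)=2^{-j-2}.\]
Hence $v\leq2^{-j-2}g\leq2^{-j-2}H$ there. Since $\varepsilon_j+2^{-j-2}=\varepsilon_{j+1}$, this proves \eqref{induction} for $j+1$.

\emph{Step 3: Conclusion.} Taking $j=J$ in \eqref{induction}, we find that
\[h\geq\frac\delta2H\geq\delta(t_J-t_0)\Ric\geq\frac{\delta\tau_0}{2}\Ric\]
in $B_{t_J}(p,1)$ at time $t_J$. We take the trace and apply Lemma~\ref{square root} to obtain
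\[\frac{\delta\tau_0}{2}R\leq\Delta u\leq C_0+\sqrt R.\]
As $\delta\leq1$, it follows that $R\leq C\delta^{-2}$. Inserting \eqref{delta} and \eqref{radius} completes the proof.
\end{proof}

To deduce Theorem~\ref{main}, we use three standard results.

\begin{itemize}
\item \emph{Injectivity radius} \cite{Sha}. If a complete metric on $\mathbb{R}^n$ has sectional curvatures in $[0,\Lambda]$, then its soul is a point and its injectivity radius is at least $\pi/\sqrt\Lambda$.

\item \emph{No local collapsing} (\cite[Section~4]{Per1}; see \cite{CTY} for entropy monotonicity in the noncompact case). Suppose that a flow on $[0,T)$ starts from a metric with curvature bounded by $\Lambda$ and injectivity radius at least $\iota>0$. There is a constant $\kappa=\kappa(n,\Lambda,\iota,T)>0$ such that $\vol B_t(x,r)\geq\kappa r^n$ whenever $r\leq\sqrt T$ and $|\Rm|(\cdot,t)\leq r^{-2}$ in $B_t(x,r)$.

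\item \emph{Pseudolocality} (\cite[Section~10]{Per1}, \cite{Lu}). There is a constant $\eta=\eta(n,\kappa)>0$ with the following property. If $|\Rm|(\cdot,s)\leq r^{-2}$ in $B_s(p,r)$ and $\vol B_s(p,r)\geq\kappa r^n$, then $|\Rm|(\cdot,t)\leq(\eta r)^{-2}$ in $B_t(p,\eta r)$ for all $t\in[s,s+(\eta r)^2]$ at which the flow is defined.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that \eqref{integral bound} fails for every $c>0$. Then there are times $s_i\to T$ with $L(s_i)^2=o(|\log(T-s_i)|)$. Choose $J_i$ so that $t_{J_i+1}\leq s_i<t_{J_i+2}$. Then $J_i\to\infty$ and $L(t_{J_i+1})^2=o(J_i)$.

Fix any point $p$, and let $r_i:=2^{-J_i/4}$. Proposition~\ref{local estimate} shows that, when $i$ is large,
\[|\Rm|(\cdot,t_{J_i})\leq r_i^{-2}\qquad\text{in }B_{t_{J_i}}(p,r_i).\]
By the first two results above, this ball has volume at least $\kappa r_i^n$, where $\kappa>0$ does not depend on $i$.

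Since $T-t_{J_i}=\tau_0r_i^4$, we can fix $i$ so large that $T-t_{J_i}\leq(\eta r_i)^2$. Pseudolocality then bounds the curvature in $B_t(p,\eta r_i)$ for all $t\in[t_{J_i},T)$. These balls all contain $B_{t_{J_i}}(p,\eta r_i)$, so $p$ is not singular. As $p$ was arbitrary, we have proved \eqref{integral bound}.

If \eqref{rate} were false, then for each $\varepsilon>0$ we would have
\[K(t)\leq\varepsilon^2(T-t)^{-2}|\log(T-t)|^{-1}\]
for $t$ near $T$. Here we have used that the right-hand side increases to infinity. Integration would give $L(t)\leq C(\varepsilon)+2\varepsilon\sqrt{|\log(T-t)|}$, contradicting \eqref{integral bound} for $\varepsilon<c/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{splitting}]
We split the flow using Proposition~\ref{ni}(i). The factor diffeomorphic to $\mathbb{R}^m$ inherits the curvature bound, so by Theorem~\ref{main} it has no singular points.
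\end{proof}

\section{A solution attaining the optimal rate}\label{example section}

In this section we prove Theorem~\ref{example}. Let $m:=n-1\geq2$. We consider rotationally symmetric metrics $ds^2+r^2g_{\mathbb{S}^m}$ on $\mathbb{R}^n$ with $r_s>0$. It is convenient to use $x:=r^2$ as a coordinate, and to regard $w:=r_s^2$ as a function of $x$. The sectional curvatures of the radial and tangential planes are then
\[K_0=-w_x,\qquad K_1=\frac{1-w}{x}.\]

The initial metric is defined on $0\leq x<1$ by
\[w_0(x):=\tfrac13(1-x)^2\big(3-\log(1-x)\big).\]
It is smooth at the origin, since $w_0(0)=1$. It is complete, since $\int^1w_0^{-1/2}\,dr=\infty$. The function $w_0$ is convex and strictly decreasing, with $w_0'(0)=-\frac53$, so
\begin{equation}\label{initial curvature}
0<K_0\leq K_1\leq\tfrac53.
\end{equation}

Let $g(t)$, $t\in[0,T_*)$, be the maximal solution starting from this metric \cite{Shi}. It is rotationally symmetric by uniqueness \cite{CZ}, and has positive curvature operator by the maximum principle. In particular, at each time $r$ is a strictly concave and strictly increasing function of $s$. At a fixed point of the manifold,
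\begin{equation}\label{r evolution}
r_t=r_{ss}-(m-1)\frac{1-r_s^2}{r}.
\end{equation}
We set
\[T:=\frac1{2(m-1)},\qquad\theta(t):=2(m-1)(T-t).\]

\begin{lemma}\label{properties}
For each $t<T_*$ the range of $x$ is $[0,\theta(t))$, and $K_0\leq K_1$. In particular, $T_*\leq T$.
\end{lemma}

\begin{proof}
By \eqref{r evolution} we have $r\leq1$. Since $r$ is concave and increasing, $r_s\to0$ as $s\to\infty$, and $r_{ss}$ is integrable. For $t>0$, Shi's estimates show that $r_{ss}=-rK_0$ is Lipschitz in $s$, so it tends to zero as well.

We now integrate $(r^2)_t=2rr_{ss}-2(m-1)(1-r_s^2)$ in time at a fixed point, and send this point to infinity. By dominated convergence, $r^2\to1-2(m-1)t=\theta(t)$.

As computed by Angenent and Knopf \cite{AK}, the function $\alpha:=r^2(K_1-K_0)$ satisfies
\[\Box\alpha=-4\frac{r_s}{r}\,\alpha_s-4(m-1)\frac{r_s^2}{r^2}\,\alpha.\]
It vanishes at the origin, is bounded on compact time intervals, and is nonnegative initially by \eqref{initial curvature}. Let $\psi$ be the function \eqref{psi} centred at the origin, and note that $\psi_s\geq0$. The equation shows that, for $\varepsilon>0$, the function $\alpha+\varepsilon\psi$ cannot have a first zero. Letting $\varepsilon\to0$ gives $\alpha\geq0$.
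\end{proof}

From now on, time derivatives are taken at fixed $x$. Differentiating \eqref{r evolution}, and using the commutator $[\partial_t,\partial_s]=-m(r_{ss}/r)\partial_s$ before changing variables, one finds
\[w_t-2(m-1)w_x=4xww_{xx}-2xw_x^2+2(m-1)\frac{w(1-w)}{x}.\]

We introduce $y:=w/K_1$, which is positive and smooth up to $x=0$. In terms of $y$,
\begin{equation}\label{y curvature}
w=\frac{y}{x+y},\qquad K_1=\frac1{x+y}.
\end{equation}
Writing $P:=xy_x-y$, we have
\[w_x=\frac{P}{(x+y)^2},\qquad w_{xx}=\frac{xy_{xx}}{(x+y)^2}-\frac{2P(1+y_x)}{(x+y)^3},\]
and the equation for $w$ becomes
\begin{equation}\label{y evolution}
y_t-2(m-1)y_x=\mathcal{E}[y],\qquad\mathcal{E}[y]:=\frac{4xyy_{xx}}{x+y}-\frac{8yP(1+y_x)+2P^2}{(x+y)^2}.
\end{equation}
At $x=0$ this reduces to
\begin{equation}\label{origin}
y_t=(2m+6)y_x+6.
\end{equation}

Our barrier is built from the function
\[Y(\xi,t):=\gamma(t)\,\xi^2(3-\log\xi),\qquad\gamma(t):=\frac1{10+6t},\]
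where $0<\xi\leq1$.

\begin{lemma}\label{barrier}
For $t<T_*$ and $0\leq x<\theta(t)$, we have $y(x,t)\geq Y(\theta(t)-x,t)$.
\end{lemma}

\begin{proof}
Let primes denote derivatives with respect to $\xi$, and write $\sigma:=3-\log\xi\geq3$. We have $Y'=\gamma\xi(2\sigma-1)$ and $Y''=\gamma(2\sigma-3)$. Therefore
\begin{equation}\label{Y bounds}
0<Y'\leq5\gamma\leq\tfrac12,\qquad4YY''-2(Y')^2=-\gamma^2\xi^2(4\sigma+2)\geq-5\gamma Y.
\end{equation}

Fix $\varepsilon\in(0,1)$, and define $z(x,t):=Y(\theta(t)-\varepsilon-x,t)$ for $0\leq x<\theta(t)-\varepsilon$. Since $\partial_t-2(m-1)\partial_x$ annihilates $\theta-x$, and $\gamma_t=-6\gamma^2$, we have
\[z_t-2(m-1)z_x=-6\gamma Y.\]
To estimate $\mathcal{E}[z]$, we note that $z_x=-Y'$ and $P=-(Y+xY')$. Using $Y'\leq\frac12$, we obtain
\begin{align*}
-8zP(1+z_x)-2P^2&\geq4Y(Y+xY')-2(Y+xY')^2\\
&=2Y^2-2x^2(Y')^2.
\end{align*}
Since $0\leq x/(x+Y)\leq1$, it follows from \eqref{Y bounds} that
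\[\mathcal{E}[z]\geq\frac{x}{x+Y}\big(4YY''-2(Y')^2\big)\geq-5\gamma Y.\]
Thus $z$ is a strict subsolution of \eqref{y evolution}. This includes the point $x=0$, where $z_t<(2m+6)z_x+6$.

At $t=0$, \eqref{initial curvature} gives $y\geq\frac35w_0=2Y(1-x,0)>z$. On the curve $x=\theta(t)-\varepsilon$ we have $y>0$, whereas $z$ extends continuously by zero. So if the inequality $y>z$ ever fails, there is a first time $t>0$ and a point $x<\theta(t)-\varepsilon$ at which $y=z$. At this point $y_t\leq z_t$.

If $x>0$, then $y_x=z_x$ and $y_{xx}\geq z_{xx}$, so \eqref{y evolution} implies $y_t>z_t$. If $x=0$, then $y_x\geq z_x$, and \eqref{origin} again implies $y_t>z_t$. Both cases are impossible, so $y>z$. The claim follows on letting $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
By Lemma~\ref{properties}, \eqref{y curvature} and Lemma~\ref{barrier},
\[|\Rm|\leq C(n)K_1\leq\frac{C(n)}{x+Y(\theta-x,t)}.\]
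At each point, either $x\geq\theta/2$ or $\theta-x\geq\theta/2$. Since $Y$ is increasing in $\xi$, and $Y(\xi,t)\leq\xi$ by \eqref{Y bounds}, the denominator is at least $Y(\theta/2,t)$ in both cases. Hence
\[\sup_{\mathbb{R}^n}|\Rm|\leq\frac{C}{\theta^2\,(3-\log(\theta/2))}.\]
This shows that $T_*=T$, and gives the stated bound.

Finally, $(K_1)_x=(K_0-K_1)/x\leq0$. The value of $K_1$ at the origin is therefore at least its limit at infinity, which is $1/\theta(t)$. So the origin is a singular point.
\end{proof}

\section{Type~I ancient solutions without noncollapsing}\label{ancient section}

We conclude with the proof of Theorem~\ref{ancient}. The observation is that Ni's splitting confines all collapsing to the compact factor. For positive sectional curvature, the injectivity radius argument below is well known (see \cite[Chapter~9]{CLN}).

\begin{proof}[Proof of Theorem~\ref{ancient}]
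We apply Proposition~\ref{ni}(i) on some time interval, and extend the splitting to all times using \cite{CZ, Kot}. This exhibits $(M,g(t))$ as the product of a compact solution with a Type~I ancient solution $(M',g'(t))$, where $M'$ is diffeomorphic to $\mathbb{R}^m$. It suffices to show that $g'(t)$ is flat.

For each $s<T$, the metric $(T-s)^{-1}g'(s)$ has nonnegative sectional curvature, and its curvature is bounded independently of $s$. By Sharafutdinov's estimate, its injectivity radius is bounded from below independently of $s$. We apply the no local collapsing theorem to the flows starting from these metrics, and then undo the rescaling. This yields a constant $\kappa>0$, independent of $s$, such that $g'(t)$ is $\kappa$-noncollapsed on scales up to $\sqrt{T-s}$ for $t\in[s,T]$. Letting $s\to-\infty$, we see that $g'(t)$ is $\kappa$-noncollapsed on all scales.

If $g'(t)$ were not flat, it would be a simply connected, noncompact Type~I ancient $\kappa$-solution with nonnegative sectional curvature. By \cite[Theorem~1.1]{LRA}, it would then be the product of a Euclidean space with a closed manifold of dimension at least two. This is impossible, because $M'$ is contractible.
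\end{proof}

\end{document}
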